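\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue},urlcolor={red}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\n}{\Vert}
\newcommand{\one}{{\bf 1}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Matsaev's inequality fails with every constant]
{Matsaev's inequality for contractions on $L^p$ fails with every constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $1<p<\infty$, $p\ne2$, we construct a contraction $T$ on $\ell^p$
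which satisfies no estimate $\n P(T)\n\le C\n P(S)\n$, where $P$ ranges over
the polynomials and $S$ is the shift on $\ell^p(\Z)$. The logarithmic loss in the
transference inequality for power bounded operators is attained by $T$, and
$T$ has no bounded dilation on any superreflexive space. There are corresponding
examples of contraction semigroups on $L^p(0,1)$.
\end{abstract}


\maketitle

\section{Introduction}

Let $1<p<\infty$ and let $S$ be the right shift on $\ell^p(\Z)$. For a
polynomial $P$ we write
$$\n P\n_{M_p}:=\n P(S)\n .$$
This is the norm of $P$ as a Fourier multiplier, and for $p=2$ it is the supremum
of $|P|$ on the unit circle. In 1966 Matsaev conjectured (see \cite{Ni}) that von
Neumann's inequality extends to all contractions $T$ on $L^p$-spaces, in the form
\begin{equation}\label{eq:mats}
\n P(T)\n\le C\n P\n_{M_p}
\end{equation}
with $C=1$. For the functional calculus of $T$ any finite constant would serve
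equally well. Our main result shows that there is none, even if $C$ is allowed
to depend on $T$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $p\ne2$. There is a contraction $T$ on $\ell^p$ with the
following properties.
\begin{enumerate}
\item There is a constant $c_p>0$ such that for every integer $k\ge1$ one can find
$N\ge1$ and a nonzero polynomial $P(z)=\sum_{N\le n<2^kN}a_nz^n$ with
$$\n P(T)\n\ge c_p\,k\,\n P\n_{M_p}.$$
\item There is no representation
\begin{equation}\label{eq:dil}
T^n=QU^nJ,\qquad n\ge0,
\end{equation}
in which $Y$ is a superreflexive Banach space, $J:\ell^p\to Y$ and $Q:Y\to\ell^p$
are bounded, and $U$ is invertible on $Y$ with $\sup_{n\in\Z}\n U^n\n<\infty$.
\end{enumerate}
\end{theorem}

We also obtain a version for $C_0$-semigroups.

Inequality \eqref{eq:mats} holds with $C=1$ if $T$ is dominated by a positive
contraction. This follows from the dilation theorem of Akcoglu and Sucheston, its
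extensions, and transference \cite{AS,CRW,Pe81}. Drury \cite{Dr} found, with the
help of a computer, a $2\times2$ matrix for which $C=1$ fails when $p=4$.
Operators satisfying \eqref{eq:mats} with some $C$ are called {\em $p$-polynomially
bounded}, and a representation \eqref{eq:dil} with $Y$ an $L^p$-space is called a
{\em loose dilation}; see Arhancet and Le Merdy \cite{AL} and the survey
\cite[Section 2]{Fa}. To our knowledge it was not known, for any $p\neq2$, whether
every contraction has either of these properties.

The growth in (1) is the largest possible. Extending a Hilbert space theorem of
Peller \cite{Pe82}, Haase \cite{Ha} proved that every power bounded operator $T$
on an $L^p$-space satisfies
\begin{equation}\label{eq:haase}
\n P(T)\n\le C_{p}\,\big(1+\log(b/a)\big)\sup_{n\ge0}\n T^n\n^2\,\n P\n_{M_p},
\qquad P(z)=\sum_{a\le n\le b}a_nz^n ,
\end{equation}
for $1\le a\le b$. Thus for $p\ne2$ this estimate does not improve when $T$ is
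assumed to be a contraction. The integers $N$ in our examples are very large,
and we do not determine the optimal growth in terms of the degree of $P$ alone.

Our starting point was the comparison of Gaussian norms with $L^p$ and Besov norms by
Kalton, van Neerven, Veraar and Weis \cite{KNVW}, which was motivated in part by the
$H^\infty$-calculus. Gaussian norms provide dilations for analytic semigroups with a bounded
$H^\infty$-calculus of angle less than $\pi/2$ \cite{FW}, and a dilation on a UMD space in turn
yields a bounded $H^\infty$-calculus; see \cite{Fa}. Since UMD spaces are superreflexive, part (2)
shows that contractivity does not provide such a dilation. Both halves of our proof use the
difference between the two kinds of norms. In Section~\ref{sec:matrix} we pass from
Rademacher sums to disjointly supported sums, one tensor factor at a time, and obtain
a counterexample with matrix coefficients. In Section~\ref{sec:scalar} we show
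that scalar convolution operators on $L^p$ can reproduce arbitrary matrices. The
reason is that a Gaussian norm is invariant under all unitaries, and not only under
translations.

\medskip
All spaces are complex, and $1/p+1/p'=1$. Since
$\n P\n_{M_p}=\n P\n_{M_{p'}}$ and superreflexivity is self-dual, taking adjoints
reduces Theorem~\ref{thm:main} to the case $p>2$. In the proofs we therefore
assume that $2<p<\infty$. Direct sums are $\ell^p$-sums.

\subsection{Tensor products}
For $X=L^p(\mu)$ and $Y=L^p(\nu)$ we write $X\ot Y:=L^p(\mu\times\nu)$.
By Fubini's theorem, bounded operators between $L^p$-spaces satisfy
$$\n A\ot B\n=\n A\n\,\n B\n .$$
This will be used without further comment. A finite-dimensional $L^p$-space is isometric to
some $\ell^p_n$, so a countably infinite direct sum of nonzero such spaces is isometric to $\ell^p$.

\subsection{Convolution operators}
For a finite abelian group $G$ we denote the translations on $L^p(G)$ by
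$\lambda(g)f=f(\cdot-g)$. A {\em convolution operator} is a linear combination of
translations or, equivalently, an operator commuting with them. Its norm does not depend
on the normalization of the Haar measure.

Let $K:\Z\times G\to\C$ be supported in $[a,b)\times G$, where $1\le a<b$ are integers,
and let $\n K\n_{M_p}$ be the norm of convolution with $K$ on $\ell^p(\Z\times G)$. If $T$
is a contraction and $\pi$ is an isometric representation of $G$ commuting with $T$, we put
$$K(T,\pi):=\sum_{n,g}K(n,g)\,T^n\pi(g).$$
The next lemma allows us to remove the group $G$. It is an instance of the
periodization and transference arguments of \cite{dL,CW}.

\begin{lemma}\label{lem:one}
Let $K$, $T$, $\pi$ be as above, with $T$ acting on a finite-dimensional $L^p$-space $X$,
and let $0<\theta<1$. There are an integer $N\ge1$, a polynomial
$P(z)=\sum_{Na\le n<Nb}a_nz^n$, and a contraction $T'$ on a finite-dimensional $L^p$-space
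such that
$$\n P\n_{M_p}\le\n K\n_{M_p},\qquad \n P(T')\n\ge\theta\,\n K(T,\pi)\n .$$
\end{lemma}

\begin{proof}
By induction on the number of cyclic factors, it suffices to pass from
$G=\Z_q\times G'$ to $G'$ with a loss arbitrarily close to $1$. Let $N\ge2q$ be a multiple of $q$ and put
$$K'(\nu,g'):=\frac1q\sum_{i,j=0}^{q-1}\ \sum_{n:\,Nn+i+j=\nu}K(n,i+j,g'),$$
where the second argument of $K$ is read modulo $q$. This kernel is supported in
$[Na,Nb)\times G'$.

On $Y=\ell^p(\Z\times G')$ consider the operators
$W_h=\sum_{n,g'}K(n,h,g')S^{Nn}\lambda(g')$, $h\in\Z_q$. The matrix $(W_{i+j})_{i,j}$ has
norm $\n K\n_{M_p}$ on $\ell^p_q(Y)$. Indeed, after replacing $j$ by $-j$ and splitting $\Z$ into
residue classes modulo $N$, it becomes a direct sum of $N$ copies of convolution with $K$.
Convolution with $K'$ equals $q^{-1}\sum_{i,j}S^iW_{i+j}S^j$. This is the composition of
$y\mapsto(S^jy)_j$, the above matrix, and $(y_i)_i\mapsto q^{-1}\sum_iS^iy_i$. The first and the last of
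these maps have norms $q^{1/p}$ and $q^{-1/p}$. Hence $\n K'\n_{M_p}\le\n K\n_{M_p}$.

Let $T$ and $\pi$ act coordinatewise on $\ell^p_N(X)$, and put
$$\Gamma(x_0,\dots,x_{N-1}):=(Tx_{N-1},x_0,\dots,x_{N-2}),\quad
T':=\pi(1,0)\Gamma,\quad\pi'(g'):=\pi(0,g').$$
Then $T'$ is a contraction commuting with $\pi'$, and
$T'^{\,Nn+j}=T^n\pi(j,0)\Gamma^j$. If ${\bf x}=(x,\dots,x)$, then the $l$-th
coordinate of $\Gamma^j{\bf x}$ equals $x$ for $l\ge j$. Since $i+j$ takes every value
modulo $q$ exactly $q$ times, the $l$-th coordinate of $K'(T',\pi'){\bf x}$ equals
$K(T,\pi)x$ for all $l\ge2q-2$. Therefore
$$\n K'(T',\pi')\n\ge(1-2q/N)^{1/p}\n K(T,\pi)\n,$$
and we may take $N$ as large as we please.
\end{proof}

\subsection{Rademacher and Gaussian sums}
We write $r_1,\dots,r_M$ for the coordinate functions on $\{-1,1\}^M$ with the uniform
probability measure, and $\kappa_p$ for the constant in Khintchine's inequality
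$\n\sum_lx_lr_l\n_p\le\kappa_p\n x\n_2$. By $\gamma$ we denote a standard complex Gaussian variable.

We need the central limit theorem in the following form. For each $m$ let
$\xi_{m,1},\dots,\xi_{m,m}$ be independent complex random variables with
$\E\xi_{m,i}=\E\xi_{m,i}^2=0$. Suppose that, as $m\to\infty$ along some sequence,
$\max_i\n\xi_{m,i}\n_\infty\to0$ and $\sum_i\E|\xi_{m,i}|^2\to s^2$, where $s\ge0$. Then
\begin{equation}\label{eq:clt}
\Big\n\sum_{i=1}^m\xi_{m,i}\Big\n_p\to s\n\gamma\n_p .
\end{equation}
Indeed, the sums converge in distribution to $s\gamma$ by Lindeberg's theorem, and their
moments of order $2p$ are bounded by Rosenthal's inequality \cite{Ro}.

\section{Results for matrix coefficients}\label{sec:matrix}

Both results of this section are derived from one construction.

\begin{lemma}\label{lem:chain}
Let $L\ge2$. There exist finite-dimensional $L^p$-spaces $Z$ and $X_s,Z_s,Z'_s$
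$(1\le s\le L)$, contractions $T_s:X_s\to X_{s+1}$ $(s<L)$ and $R_s:Z_s\to Z$, operators
$H_t:Z\to Z'_t$ of norm at most $\kappa_p$, unit vectors $u_s\in X_s\ot Z_s$, and vectors
$v_t\in X_t\ot Z'_t$ of norm at least $1$, with the following properties. Here
$T_{ts}:=T_{t-1}\cdots T_s$ and $T_{ss}:=I$.
\begin{enumerate}
\item If $s\le t$, then $(T_{ts}\ot H_tR_s)u_s=v_t$.
\item If $s>t$, then $\n H_tR_s\n\le\kappa_p/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=\frac12-\frac1p>0$ and choose $M$ with $M^\sigma\ge L$. Let
$E=L^p(\{-1,1\}^M)$, let $F=\ell^p_M$ with unit vector basis $(e_l)$, and define
$$R:E\to F,\quad Rf=(\E fr_l)_{l=1}^M,\qquad
H:F\to E,\quad Hx=M^{-\sigma}\sum_{l=1}^Mx_lr_l .$$
We have $\n Rf\n_p\le\n Rf\n_2\le\n f\n_2\le\n f\n_p$ and
$\n Hx\n_p\le\kappa_pM^{-\sigma}\n x\n_2\le\kappa_p\n x\n_p$. Hence
\begin{equation}\label{eq:HR}
\n R\n\le1,\qquad\n H\n\le\kappa_p,\qquad\n HR\n\le\kappa_pM^{-\sigma}\le\kappa_p/L .
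\end{equation}
The vectors
$$\xi=M^{-\frac1p}\sum_le_l\ot r_l,\qquad
\eta=M^{-\frac1p}\sum_lr_l\ot e_l,\qquad
\zeta=M^{-\frac1p}\sum_le_l\ot e_l$$
have norm one in $F\ot E$, $E\ot F$ and $F\ot F$, respectively. They satisfy
\begin{equation}\label{eq:slot}
(I\ot R)\xi=\zeta=(R\ot I)\eta,\qquad
\n(I\ot H)\eta\n_p\ge\Big\n M^{-\frac12}\sum_lr_l\ot r_l\Big\n_2=1 .
\end{equation}

We now take $L$-fold tensor products:
$$X_s=F^{\ot(s-1)}\ot E^{\ot(L-s+1)},\qquad
Z_s=E^{\ot(s-1)}\ot F^{\ot(L-s+1)},\qquad Z=F^{\ot L}.$$
The space $Z'_t$ is obtained from $Z$ by replacing the $t$-th factor by $E$. Let $T_s$ apply $R$ in
factor $s$, let $R_s$ apply $R$ in the factors $1,\dots,s-1$, and let $H_t$ apply $H$ in factor $t$.
If $s>t$, then $H_tR_s$ acts by $HR$ in factor $t$ and by contractions in all other
factors. Thus (2) follows from \eqref{eq:HR}.

Pairing the $i$-th factor of $X_s$ with the $i$-th factor of $Z_s$, put
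$$u_s=\xi^{\ot(s-1)}\ot\eta^{\ot(L-s+1)} .$$
For $s\le t$, \eqref{eq:slot} gives
$(T_{ts}\ot R_s)u_s=\zeta^{\ot(t-1)}\ot\eta^{\ot(L-t+1)}$, which does not depend on $s$.
Let $v_t$ be the image of this vector under $I\ot H_t$. Then (1) holds, and $\n v_t\n\ge1$ by
\eqref{eq:slot}.
\end{proof}

Let $T^{(L)}$ be the contraction on $X=\bigoplus_{s=1}^LX_s$ which maps $X_s$ into $X_{s+1}$
by $T_s$ and vanishes on $X_L$. The logarithm in the next theorem is the classical one produced by
triangular truncation of the Hilbert matrix, cf.\ \cite{KP}.

\begin{theorem}\label{thm:matrix}
There is a constant $C_p$ with the following property. For every $L\ge2$ there are operators
$A_1,\dots,A_{L-1}$ on some $\ell^p_n$ such that
$$\Big\n\sum_{\nu=1}^{L-1}S^\nu\ot A_\nu\Big\n\le C_p,\qquad
\Big\n\sum_{\nu=1}^{L-1}(T^{(L)})^\nu\ot A_\nu\Big\n\ge\tfrac12\log L .$$
\end{theorem}

\begin{proof}
Identify $\bigoplus_sZ_s\oplus\bigoplus_tZ'_t$ with $\ell^p_n$. Let $A_\nu$ map $Z_s$ into
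$Z'_{s+\nu}$ by $\nu^{-1}H_{s+\nu}R_s$ when $s+\nu\le L$, and let it vanish on all other summands.

For each $i\in\Z$, the operator $\sum_\nu S^\nu\ot A_\nu$ maps $\bigoplus_s(\delta_{i+s}\ot Z_s)$ into
$\bigoplus_t(\delta_{i+t}\ot Z'_t)$. Its norm therefore equals that of the block matrix
$$a=\Big(\frac{\one_{s<t}}{t-s}\,H_tR_s\Big)_{t,s}:\ \bigoplus_sZ_s\to\bigoplus_tZ'_t .$$
Let $\widetilde a$ be the same matrix with $\one_{s<t}$ replaced by $\one_{s\ne t}$. It is the product
of $\diag(H_t)$, the matrix $(\one_{s\neq t}/(t-s))\ot I_Z$, and $\diag(R_s)$. Thus
$\n\widetilde a\n\le\kappa_ph_p$, where $h_p<\infty$ is the norm of the discrete Hilbert transform on
$\ell^p(\Z)$. By Lemma~\ref{lem:chain}(2), each block of the $L\times L$ matrix $\widetilde a-a$ has
norm at most $\kappa_p/L$. Hence $\n a\n\le C_p:=\kappa_p(h_p+1)$.

The vector $u=\sum_su_s$ has norm $L^{1/p}$, and by Lemma~\ref{lem:chain}(1),
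$$\Big(\sum_\nu(T^{(L)})^\nu\ot A_\nu\Big)u=\sum_{t=1}^L\Big(\sum_{s<t}\frac1{t-s}\Big)v_t .$$
The $v_t$ lie in different summands, and the inner sum is at least $\log t$. So the norm of
the operator is at least
\[
\Big(\frac1L\sum_{t=1}^L(\log t)^p\Big)^{1/p}\ge\frac{\log L!}{L}\ge\tfrac12\log L .\qedhere
\]
\end{proof}

For the second result we recall that a Banach space $Y$ is superreflexive if and only if all its
ultrapowers are reflexive, and that $\ell^p(Y)$ is then superreflexive as well; see \cite{Pi}.
The obstruction below is James's criterion for nonreflexivity.

\begin{theorem}\label{thm:dil}
The contraction $T=\bigoplus_{L\ge2}T^{(L)}$ has no representation \eqref{eq:dil} on a
superreflexive space.
\end{theorem}

\begin{proof}
Suppose that \eqref{eq:dil} holds with $Y$ superreflexive, and fix $L$. Let $J_s:X_s\to Y$ be the
restriction of $U^{-s}J$, and let $Q_t:Y\to X_t$ be $QU^t$ followed by the coordinate projection.
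These operators are bounded by a constant $C$ independent of $s,t,L$, and
$Q_tJ_s=T_{ts}$ for $s\le t$.

Choose functionals $v_t^*$ with $\n v_t^*\n\le1$ and $\lb v_t,v_t^*\rb=1$. Regard $Y\ot Z$ as
$\ell^p_{\dim Z}(Y)$, a complemented subspace of $\ell^p(Y)$, and define vectors and functionals by
$$w_s:=(J_s\ot I)(I\ot R_s)u_s,\qquad
\omega_t(w):=\big\lb(I\ot H_t)(Q_t\ot I)w,\,v_t^*\big\rb .$$
Then $\n w_s\n\le C$, $\n\omega_t\n\le\kappa_pC$, and
$\omega_t(w_s)=\lb(Q_tJ_s\ot H_tR_s)u_s,v_t^*\rb$. As $Q_tJ_s$ acts between $L^p$-spaces,
Lemma~\ref{lem:chain} gives
$$\omega_t(w_s)=1\quad(s\le t),\qquad|\omega_t(w_s)|\le\kappa_pC^2/L\quad(s>t).$$

Let $L\to\infty$ along a free ultrafilter. In an ultrapower of $\ell^p(Y)$ we obtain a bounded
sequence $(w_s)_{s\ge1}$ and a bounded sequence of functionals $(\omega_t)_{t\ge1}$ with
$\omega_t(w_s)=\one_{s\le t}$. By reflexivity they have weak cluster points $w$ and $\omega$. Since
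$\omega_t(w)=0$ for all $t$, we have $\omega(w)=0$. Since $\omega(w_s)=1$ for all $s$, we have
$\omega(w)=1$. This is a contradiction.
\end{proof}

\section{Results for scalar coefficients}\label{sec:scalar}

Theorem~\ref{thm:main}(1) will follow from Theorem~\ref{thm:matrix} and the next result, which
turns matrix coefficients into scalar ones at a cost independent of their size.

\begin{theorem}\label{thm:sim}
Let $2<p<\infty$ and $n\ge1$. There exist a finite abelian group $G$, an $L^p$-space $Y$, and
operators
$$\Phi:L^p(G)\to\ell^p_n\ot Y,\quad\Psi:\ell^p_n\ot Y\to L^p(G),\quad
J:\ell^p_n\to L^p(G),\quad Q:L^p(G)\to\ell^p_n$$
with $\n\Phi\n,\n Q\n\le2$ and $\n\Psi\n,\n J\n\le1$, such that for every $n\times n$ matrix $a$
the operator
$$m_a:=\Psi(a\ot I_Y)\Phi$$
is a convolution operator and satisfies $Qm_aJ=a$.
\end{theorem}

There is no such result for $p=2$. A bounded map into a commutative $C^*$-algebra is
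completely bounded with the same norm, so that transposition of $n\times n$ matrices would
have completely bounded norm at most $4$ for all $n$.

We need two lemmas, one for the column index of $a$ and one for the row index. The first uses the
familiar mutually unbiased bases formed by quadratic phases, cf.\ \cite{WF}.

\begin{lemma}\label{lem:in}
For every $n\ge1$ there are a prime $N$, convolution operators $\phi_1,\dots,\phi_n$ on
$\ell^p(\Z_N)$, and unit vectors $x_1,\dots,x_n\in\ell^p(\Z_N)$ such that
$$\Big(\sum_{k=1}^n\n\phi_kf\n_p^p\Big)^{1/p}\le2\n f\n_p\quad(f\in\ell^p(\Z_N)),
\qquad(\phi_kx_k)(0)=1\quad(1\le k\le n).$$
\end{lemma}

\begin{proof}
Let $N>2n$ be prime, write $e(g)=\exp(2\pi ig/N)$, and put
$$\phi_kf(h)=N^{-1/p'}\sum_{g\in\Z_N}e\big(k(h-g)^2\big)f(g),\qquad x_k(g)=N^{-1/p}e(-kg^2).$$
Then $\n x_k\n_p=1$ and $(\phi_kx_k)(0)=1$. Define
$\mathcal Ff(k,h):=N^{1/p'-1/2}\phi_kf(h)$. The entries of $\mathcal F\mathcal F^*$ are
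$$\frac1N\sum_{g}e\big(k(h-g)^2-k'(h'-g)^2\big).$$
For $k=k'$ this equals $\delta_{hh'}$, and for $k\neq k'$ it is a Gauss sum of modulus $N^{-1/2}$.
In particular $\mathcal F$ is a column of $n$ unitaries. Thus $\mathcal F\mathcal F^*=I+B$ with
$\n B\n_{\ell^2\to\ell^2}\le n$ and $\n B\n_{\ell^1\to\ell^\infty}\le N^{-1/2}$. By the
Riesz--Thorin theorem, $\n B\n_{\ell^{p'}\to\ell^p}\le n^{2/p}N^{1/p-1/2}$, which is at most $1$ for large
$N$. For such $N$ we have $\n\mathcal F\n^2_{\ell^2\to\ell^p}\le2$. It remains to note that
$N^{1/2-1/p'}\n f\n_2\le\n f\n_p$.
\end{proof}

The second lemma is the main step. It provides $n$ translation invariant operators which are all
large on one and the same vector, although their outputs can never add up coherently.

\begin{lemma}\label{lem:out}
For every $n\ge1$ there are a finite abelian group $G$, an integer $D$, convolution operators
$\psi_{jd}$ on $L^p(G)$ $(1\le j\le n$, $1\le d\le D)$, and functions $z_1,\dots,z_D\in L^p(G)$ with
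$\sum_d\n z_d\n_p^p\le1$, such that
\begin{enumerate}
\item $\big\n\sum_{j,d}\psi_{jd}f_{jd}\big\n_p\le\big(\sum_{j,d}\n f_{jd}\n_p^p\big)^{1/p}$ for all
$f_{jd}\in L^p(G)$;
\item $\big\n\sum_d\psi_{jd}z_d\big\n_p\ge\frac12$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
All measures in this proof are probability measures.

{\em Step 1: an operator with many extremal vectors.}
Let $\Sigma$ be the Euclidean unit sphere of $\C^2$ with its uniform measure $\mu$. A unitary $V$ on
$\C^2$ acts isometrically on $L^p(\Sigma)$ by $Vf=f\circ V^{-1}$. The number
$c=\n\lb\cdot,h\rb\n_{L^{p'}(\Sigma)}$ is the same for all $h\in\Sigma$. By H\"older's inequality,
$$\Lambda f:=\frac1c\int_\Sigma f(e)\,e\,d\mu(e)$$
defines a contraction from $L^p(\Sigma)$ to $\C^2$, and $\Lambda V=V\Lambda$. For $h\in\Sigma$ put
$$x_h(e):=c^{1-p'}|\lb e,h\rb|^{p'-2}\,\overline{\lb e,h\rb}.$$
Then $|x_h|^p=c^{-p'}|\lb\cdot,h\rb|^{p'}$, so $\n x_h\n_p=1$. Also $\lb\Lambda x_h,h\rb=1$, and
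hence $\Lambda x_h=h$. Finally, $Vx_h=x_{Vh}$.

Let $\omega=e^{2\pi i/8}$ and $\varepsilon=\diag(1,-1)$. The group $\Z_8$ acts on $\C^2$ by
$$\rho(g):=\diag(\omega^g,\omega^{5g})=\omega^g\varepsilon^g.$$
For $h=(h_1,h_2)\in\C^2$ define the function $\widehat h(g):=h_1\omega^{-g}+h_2\omega^{-5g}$ on $\Z_8$.
The map $h\mapsto\widehat h$ intertwines $\rho$ with $\lambda$, and
\begin{equation}\label{eq:mom}
\E\widehat h=\E\widehat h^{\,2}=0,\qquad\E|\widehat h|^2=|h|^2 .
\end{equation}

For $m\ge1$ let $X_m=L^p(\{1,\dots,m\}\times\Sigma)$, and write its elements as $f=(f_i)_{i=1}^m$. The
group $\Z_8^m$ acts isometrically on $X_m$ by $(f_i)_i\mapsto(\rho(g_i)f_i)_i$. The operator
$$B_m:X_m\to L^p(\Z_8^m),\qquad(B_mf)(g):=\frac1{\sqrt m}\sum_{i=1}^m\widehat{\Lambda f_i}(g_i),$$
intertwines this action with the translations. If $\n f\n\le1$, then $m^{-1}\sum_i|\Lambda f_i|^p\le1$.
The independent summands of $B_mf$ are then bounded by $\sqrt2\,m^{1/p-1/2}$, which tends to $0$, and the sum
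of their variances is at most $1$. Applying \eqref{eq:clt} and \eqref{eq:mom} along subsequences, we
find that $\limsup_m\n B_m\n\le\n\gamma\n_p$. In the same way,
$\n B_m(\one\ot x_h)\n_p\to\n\gamma\n_p$. Hence
\begin{equation}\label{eq:ext}
\lim_{m\to\infty}\frac{\n B_m(\one\ot x_h)\n_p}{\n B_m\n}=1\qquad\text{for every }h\in\Sigma .
\end{equation}

{\em Step 2: separating the extremal vectors by invariant sets.}
Let $V=\diag(1,i)$, which commutes with $\rho$, and let $h^0=2^{-1/2}(1,1)$ and $h^1=Vh^0$. For $\alpha=0,1$
put
$$\varrho_\alpha(e):=\tfrac12\big(|x_{h^\alpha}(e)|^p+|x_{h^\alpha}(\varepsilon e)|^p\big).$$
These are continuous probability densities on $\Sigma$, invariant under $\varepsilon$ and under
multiplication by unimodular scalars. They are different, because
$\varrho_0(h^0)=2^{-1}c^{-p'}$, $\varrho_1(h^0)=2^{-p'/2}c^{-p'}$, and $p'\ne2$. Therefore
$$\beta:=\int_\Sigma\sqrt{\varrho_0\varrho_1}\,d\mu<1 .$$
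As in Kakutani's theorem on product measures \cite{Ka}, tensor powers make this difference
decisive. Choose an integer $b$ with $n\beta^{2b}\le8^{-p}$. For $1\le j\le n$ and $1\le l\le nb$ let
$\alpha(j,l)=1$ if $(j-1)b<l\le jb$, and $\alpha(j,l)=0$ otherwise. On $\Sigma^{nb}$ consider the
densities $\varrho^j=\bigotimes_l\varrho_{\alpha(j,l)}$. Let $\Omega_j$ be the set on which $j$ is
the least index maximizing $\varrho^j$. The sets $\Omega_j$ partition $\Sigma^{nb}$, and each is invariant under
$\varepsilon$ and $\rho$ in every coordinate. On $\Omega_i$ we have
$\varrho^j\le\sqrt{\varrho^i\varrho^j}$, so that
\begin{equation}\label{eq:hell}
\int_{\Omega_j^c}\varrho^j\le\sum_{i\ne j}\int\sqrt{\varrho^i\varrho^j}\le n\beta^{2b}\le8^{-p}.
\end{equation}

Let $G=(\Z_8^m)^{nb}$ and $X=X_m^{\ot nb}$, and let $\pi$ be the product action of $G$ on $X$. Put
$${\bf B}:=\big(B_m/\n B_m\n\big)^{\ot nb},\qquad
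V_j:=\bigotimes_{l=1}^{nb}(I\ot V^{\alpha(j,l)}),\qquad z:=(\one\ot x_{h^0})^{\ot nb}.$$
Then ${\bf B}:X\to L^p(G)$ is a contraction, $V_j$ is an isometry of $X$, $\n z\n=1$, and
$V_jz=\bigotimes_l(\one\ot x_{h^{\alpha(j,l)}})$. By \eqref{eq:ext} we can fix $m$ so large that
$\n{\bf B}V_jz\n\ge\frac78$ for all $j$. Regarding $\one_{\Omega_j}$ as a multiplication operator on $X$,
define
$$\psi_j:={\bf B}\,\one_{\Omega_j}V_j:X\to L^p(G).$$
Both $V_j$ and $\one_{\Omega_j}$ commute with $\pi$, so $\psi_j\pi(g)=\lambda(g)\psi_j$.
Since the $\Omega_j$ are disjoint,
\begin{equation}\label{eq:row}
\Big\n\sum_j\psi_jy_j\Big\n_p\le\Big(\sum_j\n y_j\n^p\Big)^{1/p},\qquad y_1,\dots,y_n\in X.
\end{equation}
By the invariance of $\Omega_j$ under $\varepsilon$ in each coordinate,
$\n\one_{\Omega_j^c}V_jz\n^p=\int_{\Omega_j^c}\varrho^j$. Thus \eqref{eq:hell} yields
$\n\psi_jz\n\ge\frac78-\frac18=\frac34$.

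{\em Step 3: passing to convolution operators.}
The map $\Pi:L^p(G;X)\to X$, $\Pi f=\E_g\,\pi(g)f(g)$, is a contraction, and
$\Pi\lambda(g)=\pi(g)\Pi$. The function $\widetilde z(g)=\pi(-g)z$ has norm one and satisfies $\Pi\widetilde z=z$.
Apply to the finitely many values of $\widetilde z$ the conditional expectation with respect to a
sufficiently fine finite partition. This gives a subspace $X_0\subseteq X$ isometric to some $\ell^p_D$ and
a function $z'\in L^p(G;X_0)$ with $\n z'\n\le1$ and $\n z'-\widetilde z\n\le\frac14$.

Identify $L^p(G;X_0)$ with $\ell^p_D(L^p(G))$ and write $z'=(z_d)_d$. The restriction of $\psi_j\Pi$ to
this space commutes with translations. It therefore has the form $(f_d)_d\mapsto\sum_d\psi_{jd}f_d$ with
convolution operators $\psi_{jd}$. Now (1) follows from \eqref{eq:row}, and (2) from
$\n\psi_j\Pi z'\n\ge\frac34-\frac14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
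Let $G_1$, $D$, $\psi_{jd}$, $z_d$ be given by Lemma~\ref{lem:out}. By part (2) of that lemma there are
$y_j^*\in L^p(G_1)^*$ with $\n y_j^*\n\le2$ and $\sum_d\lb\psi_{jd}z_d,y_j^*\rb=1$. Apply
Lemma~\ref{lem:in} with $nD$ in place of $n$. This gives a cyclic group $G_2$, convolution operators
$\phi_{kd}$, and unit vectors $x_{kd}$, for $1\le k\le n$ and $1\le d\le D$. Let
$$G_3=\Z_n\times\Z_n\times\Z_D,\qquad G=G_1\times G_2\times G_3,\qquad Y=\ell^p_D\ot L^p(G),$$
with counting measure on $G_2$ and $G_3$. Define
\begin{align*}
\Phi f&:=\Big(\big(I\ot\phi_{kd}\ot\lambda(0,-k,-d)\big)f\Big)_{k,d},&
Je_k&:=\sum_dz_d\ot x_{kd}\ot\delta_{(0,k,d)},\\
\Psi(f_{jd})_{j,d}&:=\sum_{j,d}\big(\psi_{jd}\ot I\ot\lambda(j,0,0)\big)f_{jd},&
Qf&:=\Big(\big\lb f(\cdot,0,(j,0,0)),y_j^*\big\rb\Big)_j .
\end{align*}
Translations are isometries, so the two lemmas give $\n\Phi\n\le2$ and $\n\Psi\n\le1$. The points of $G_3$
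which occur in the definition of $J$ are distinct, and so are those in the definition of $Q$. Hence $\n J\n\le1$ and
$\n Q\n\le2$. The operator
$$m_a=\sum_{j,k,d}a_{jk}\;\psi_{jd}\ot\phi_{kd}\ot\lambda(j,-k,-d)$$
is a convolution operator on $G$. Its term with indices $(j',k',d')$ moves the point $(0,k,d)$ of $G_3$ to
$(j',k-k',d-d')$, which equals $(j,0,0)$ only if $(j',k',d')=(j,k,d)$. Consequently
\[
(Qm_aJe_k)_j=a_{jk}\sum_d\lb\psi_{jd}z_d,y_j^*\rb\,(\phi_{kd}x_{kd})(0)=a_{jk}.\qedhere
\]
\end{proof}

We can now combine the three constructions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k\ge1$ and put $L=2^k$. Let $A_1,\dots,A_{L-1}$ be the operators on $\ell^p_n$ from
Theorem~\ref{thm:matrix}, and apply Theorem~\ref{thm:sim} with this $n$. Define a kernel $K$,
supported in $[1,L)\times G$, by $m_{A_\nu}=\sum_gK(\nu,g)\lambda(g)$. Convolution with $K$ is the operator
$$\sum_\nu S^\nu\ot m_{A_\nu}=(I\ot\Psi)\Big(\sum_\nu S^\nu\ot A_\nu\ot I_Y\Big)(I\ot\Phi),$$
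so $\n K\n_{M_p}\le2C_p$. On the other hand,
$$(I\ot Q)\,K(T^{(L)}\ot I,\,I\ot\lambda)\,(I\ot J)=\sum_\nu(T^{(L)})^\nu\ot A_\nu,$$
so $\n K(T^{(L)}\ot I,I\ot\lambda)\n\ge\frac14\log L$. Lemma~\ref{lem:one}, with $\theta=\frac12$, provides a
contraction $T'_k$ on a finite-dimensional $L^p$-space and a polynomial
$P(z)=\sum_{N\le n<2^kN}a_nz^n$ with
$$\n P\n_{M_p}\le2C_p,\qquad\n P(T'_k)\n\ge\tfrac18k\log2 .$$

Let $T$ be the direct sum of all the operators $T'_k$ and $T^{(L)}$. It is a contraction on $\ell^p$, and (1)
holds with $c_p=(\log2)/(16C_p)$. A representation \eqref{eq:dil} of $T$ would induce one of its direct summand
$\bigoplus_LT^{(L)}$. Hence (2) follows from Theorem~\ref{thm:dil}.
\end{proof}

\begin{remark}
The operator $R$ of Lemma~\ref{lem:chain} is a contraction from $L^r(\{-1,1\}^M)$ to $\ell^r_M$ for
every $2\le r\le\infty$, and $T$ is assembled from $R$ by tensor products, direct sums and permutations.
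With respect to the natural atomic measure, our example for $p>2$ is therefore contractive on $L^r$ for all
$2\le r\le\infty$. In contrast, an operator which is contractive on both $L^1$ and $L^\infty$ is
dominated by a positive contraction and satisfies \eqref{eq:mats} with $C=1$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} identifies the optimal summability index in a functional calculus of Besov type.
Let $(W_j)_{j\ge0}$ be the usual dyadic decomposition of unity on the circle: $\widehat W_j$ is supported in
$(2^{j-1},2^{j+1})$ for $j\ge1$, and $\sup_j\n W_j\n_{L^1}<\infty$. By \eqref{eq:haase}, every contraction
on $L^p$ satisfies
$$\n P(T)\n\le C\Big(\sum_{j}\n W_j*P\n_{M_p}^r\Big)^{1/r}$$
with $r=1$. For the operator of Theorem~\ref{thm:main} this fails for every $r>1$, even if $C\n P\n_{M_p}$
is added on the right. Indeed, for the polynomials in part (1) at most $k+2$ terms of the sum are nonzero, and
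$\n W_j*P\n_{M_p}\le\n W_j\n_{L^1}\n P\n_{M_p}$.
\end{remark}

Finally we turn to continuous time.

\begin{corollary}
Let $1<p<\infty$, $p\ne2$. There is a $C_0$-semigroup of contractions $(T(t))_{t\ge0}$ on $L^p(0,1)$ with
the following properties.
\begin{enumerate}
\item There is no constant $C$ such that
$$\Big\n\int_0^\infty b(t)T(t)\,dt\Big\n\le C\,\n f\mapsto b*f\n_{L^p(\R)\to L^p(\R)}
\qquad\text{for all }b\in C_c^\infty(0,\infty).$$
\item There is no representation $T(t)=QU(t)J$, $t\ge0$, in which $J$ and $Q$ are bounded and $U$ is a bounded
group on a superreflexive space.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $T$ be as in Theorem~\ref{thm:main}. On $L^p(0,1;\ell^p)$, which is isometric to $L^p(0,1)$, put
$$(T(t)f)(s):=T^{\lfloor s+t\rfloor}f\big(s+t-\lfloor s+t\rfloor\big).$$
This is a semigroup of contractions. It is strongly continuous, as one sees by considering continuous $f$ with
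compact support, and $T(n)=I\ot T^n$ for $n=0,1,\dots$. Thus (2) follows from Theorem~\ref{thm:main}(2).

For (1), let $P(z)=\sum_na_nz^n$ and $b_\delta=\sum_na_n\varphi_\delta(\cdot-n)$, where $\varphi_\delta$ is a smooth
probability density with compact support in $(0,\delta)$. Convolution with $b_\delta$ has norm at most
$\n P\n_{M_p}$ on $L^p(\R)$, and $\int b_\delta(t)T(t)\,dt\to I\ot P(T)$ strongly as $\delta\to0$. An estimate as
in (1) would therefore imply \eqref{eq:mats} for $T$, contradicting Theorem~\ref{thm:main}(1).
\end{proof}

\end{document}
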